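\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}
\newcommand{\be}{\mathbf e}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}
\newcommand{\bT}{\mathbf T}

\title{Quantum Curves as Scaling Limits of the Two-Matrix Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Douglas proposed in 1990 that the string equation $[P,Q]=1$, for operators of co-prime orders $p$ and $q$, governs a double scaling limit of a matrix model. We prove this for all $p$ and $q$, for convergent integrals over two matrices. The normalized partition function tends to an entire $\tau$-function of the string equation, and this $\tau$-function has a genus expansion.
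\end{abstract}

\section{Introduction}

A quantum curve of bi-degree $(p,q)$ is a solution of the string equation
$$[P,Q]=1$$
in ordinary differential operators of orders $p$ and $q$, see \cite{SCH}. Throughout, $p,q\ge2$ are co-prime and $n=p+q$. The first $n-1$ KP-flows preserve the bi-degree, and each orbit has a $\tau$-function. Such functions serve as partition functions of the $(p,q)$ minimal model coupled to gravity. It is on this basis that Luu and Schwarz \cite{LS} interpret their Fourier duality as the p -- q duality of 2D quantum gravity.

The link with gravity goes back to Douglas \cite{DOU}, who proposed that each string equation describes a double scaling limit of a multi-matrix model. Daul, Kazakov and Kostov \cite{DKK} argued that two matrices suffice. In terms of eigenvalues, the two-matrix integral is
\begin{equation}\label{Z}
Z_N=\frac1{N!}\int_{\kappa^N}\prod_{j<k}(x_j-x_k)(y_j-y_k)\prod_{j=1}^N e^{-N(V_1(x_j)+V_2(y_j)-x_jy_j)}\frac{dx_j\,dy_j}{2\pi i}.
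\end{equation}
Here $V_1,V_2$ are polynomials, and $\kappa$ is a sum of products of contours along which the integral converges.

There is a general theory of these limits order by order in the genus, see \cite{EO}, \cite{BE}. Much less is known for the integrals themselves. For $p=2$ one matrix is enough, and limits were established by Fokas, Its and Kitaev \cite{FIK} and in later work such as \cite{DK}, \cite{CV}, \cite{CIK}. Recently Duits, Hayford and Lee \cite{DHL} proved convergence to a $\tau$-function for the Ising model, where $(p,q)=(3,4)$. As far as we know, no other case with $p,q\ge3$ has been proved.

We treat all $(p,q)$. Take
\begin{equation}\label{V2}
V_2(y)=-y-\frac{y^2}2-\cdots-\frac{y^p}p .
\end{equation}
We construct polynomials $V_1,v_1,\dots,v_{n-1}$, a cycle $\kappa$ and a constant $a>0$, all independent of $N$, with the following property (Theorem \ref{main}). If $V_1$ is replaced by
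$$V_1+\sum_{k=1}^{n-1}t_k\,a^kN^{-1+k/n}\,v_k,$$
then, locally uniformly in $t\in\CC^{n-1}$,
$$Z_N(t)=\mathrm{const}_N\cdot e^{C_N(t)}\big(\tau(t)+o(1)\big).$$
Here $C_N$ is an explicit quadratic polynomial and $\tau$ is the $\tau$-function of a quantum curve of bi-degree $(p,q)$ with explicit Stokes data. For example, $t_1$ comes with the familiar powers $N^{-4/5}$ for $(2,3)$ and $N^{-6/7}$ for $(3,4)$, and with $N^{-8/9}$ for the tricritical Ising model $(4,5)$. In Section \ref{genus} we show that $\tau$ has a genus expansion in a suitable limit of large times.

We start from an exactly solvable model with a critical point of type $(p,1)$. Its Stokes data are carried inward along a spiral, on which the local exponent grows from $p+1$ to $p+q$. The singularities created in this way lie on a single sheet of the spectral curve, so Mergelyan's theorem lets us absorb them into $V_1$. A compactness argument then gives the limit.

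Several tools come from earlier work. Stokes data for string equations were studied by Moore \cite{MOO}, and our frames are a version of the spectral networks of \cite{GMN}. We use the Riemann-Hilbert description of biorthogonality \cite{BEH}, \cite{KM}, and we replace jumps by a $\db$-problem as in \cite{MM}. For $p=2$, Bertola and Cafasso \cite{BC} reached the Painlev\'e I hierarchy from the Kontsevich integral.

Our potential $V_1$ has complex coefficients and is not explicit. We make no claim about the particular potentials of \cite{DKK} or \cite{DHL}, and we obtain one distinguished solution of each string equation rather than all of them.

\section{Quantum curves}

\subsection{Frames}

Let $X$ be one of the two maps of degree $p$
$$X(\zeta)=\zeta^p\qquad\textrm{or}\qquad X(z)=(z-1)^pz^{1-p}.$$
The set $\Sigma$ of finite critical values is $\{0\}$ in the first case. In the second it is $\{0,x_c\}$, where $x_c<0$ is the image of the simple critical point $z_c=1-p$, and we use $\zeta=X^{1/p}=z-1+\cdots$ as a coordinate near $z=1$. Put $\rho(x)=\operatorname{dist}(x,\Sigma)$.

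Let $H$ be the space of formal sums $\sum_{k=0}^pc_k[k]$ with $\sum c_k=0$, and let $H'$ be the hyperplane $c_0=0$. A \emph{frame} consists of a finite graph in the $x$-plane and a locally constant function $e(z)\in H$ off its preimage, such that the $p$ vectors over any point form a basis. The vector $e(z)$ depends on a choice of $\sqrt{X'(z)}$ and changes sign with it. The edges are piecewise analytic, and radial near the points of $\Sigma\cup\{\infty\}$. Across an edge one has
$$e_+(z)-e_-(z)=\sum_{X(w)=X(z)}c(w,z)\,e_-(w).$$
The pairs $(z,w)$ over the closed edge, minus $\Sigma$, with $c(w,z)\ne0$ are called \emph{walls}. A point $z$ is \emph{free} if, near $z$, one has $e\in[0]+H'$ for one branch of the square root, while the vectors on all other sheets lie in $H'$. A free point is never the second member of a wall.

The frame is \emph{adapted} to a function $\Omega$ if
$$\re\Omega(z)>\re\Omega(w)\quad\textrm{for every wall }(z,w),$$
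and if the leading term of $\Omega(z)-\Omega(w)$ has positive real part along the walls tending to $\Sigma\cup\{\infty\}$. Two bases over $x$ are \emph{equivalent} if they differ by adding to each $e(z)$ a combination of the $e(w)$ with $\re\Omega(w)<\re\Omega(z)$.

An adapted frame can be smoothed. Subdivide the faces into discs and extend the basis of each face to a thin neighbourhood of its closure. Average these bases with a partition of unity that depends only on the angle near each point of $\Sigma\cup\{\infty\}$. The unipotent matrices that are triangular for a given partial order form a convex group. Hence we get a smooth family of bases $\be(x)$, and the $(w,z)$ entry of $\be^{-1}d\be$ is supported close to pairs joined by a chain of walls. The above inequalities persist there. In particular the diagonal entries vanish.

Let $\boldsymbol\Omega(x)$ be the diagonal matrix of values of $\Omega$ over $x$. To a function $\Phi(x)$ with values in $H^*$ we attach a row vector and a single-valued function of $z$:
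$$\phi=\Phi\,\be\exp(-\boldsymbol\Omega),\qquad f(z)=\phi_z\sqrt{X'(z)}.$$
Then $\Phi$ is holomorphic off $\Sigma$ if and only if
\begin{equation}\label{dbar}
\db\phi=\phi\bA,\qquad \bA=\exp(\boldsymbol\Omega)\,\be^{-1}\db\be\,\exp(-\boldsymbol\Omega).
\end{equation}
The $(w,z)$ entry of $\bA$ carries the small factor $\exp(\Omega(w)-\Omega(z))$.

\subsection{KP-flows}

The following is a form of the usual construction of solutions from Stokes data.

\begin{prop}\label{KP}
Let $X=\zeta^p$, let $m>p$ be prime to $p$, and take $\Omega=\xi=\sum_{k=1}^mt_k\zeta^k$. Fix a radial frame adapted to $t_m\zeta^m$. If $\Phi$ is entire and $f$ has polynomial growth, then $f$ has an asymptotic expansion in $\CC(\!(1/\zeta)\!)$. Let $W_t$ be the space of these expansions.
\begin{enumerate}
\item[(i)] $W_t$ is a point of index zero of the Sato Grassmannian, and depends only on the equivalence class of the frame. It evolves by the KP-flows and is stable under $\zeta^p$ and under
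\begin{equation}\label{KS}
\frac1{p\zeta^{p-1}}\frac d{d\zeta}+\frac{1-p}{2p\zeta^p}+\sum_k\frac kp\,t_k\zeta^{k-p}.
\end{equation}
\item[(ii)] $W_t$ lies in the big cell if and only if no entire $\Phi\neq0$ has $\phi=O(|x|^{-1/2})$. In that case the entire $\Phi$ with $\phi=O(|x|^{1/2})$ form a space of dimension $p$.
\item[(iii)] For fixed $t_m$, the point $W_t$ lies in the big cell for $t$ outside a proper analytic subset. If $m=p+1$ it does so for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bF_0$ be the matrix with rows $\zeta^j/\sqrt{X'}$, $0\le j<p$. The coefficient in the equation $\db\mathbf M=\mathbf M\,\bF_0\bA\bF_0^{-1}$ is single-valued, holomorphic in $t$, and rapidly decreasing with all derivatives. Cut it off to large $|x|$ and solve by the Neumann series of the Cauchy transform. This gives $\mathbf M=1+O(1/x)$, with an expansion in $1/x$ that may be differentiated in $x$ and $t$.

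The matrix $\mathbf M\bF_0\exp(\boldsymbol\xi)\be^{-1}$ is holomorphic and invertible for large $|x|$. Use its rows to extend the trivial bundle with fibre $H^*$ to a bundle $E_t$ on $\PP^1$. The degree is zero, since $\det\bF_0$ and $\det\be$ are locally constant. The entire $\Phi$ for which $f$ has polynomial growth are the sections meromorphic at $\infty$, and the sections of $E_t(k)$ are those with $f=O(\zeta^{p(k+1)-1})$. The expansions, the index and (ii) follow, using Riemann-Roch.

Passing to an equivalent frame changes $f$ by exponentially small terms. The operations $\Phi\mapsto x\Phi$ and $\Phi\mapsto\Phi'$ give $\zeta^p$ and (\ref{KS}). Differentiating a holomorphic family of sections shows that $(\partial_{t_k}+\zeta^k)f\in W_t$, which is the KP-flow.

The condition $H^0(E_t(-1))\ne0$ is analytic. If it always held, then near a generic $t$ there would be a holomorphic family $f\in W_t$ of constant negative degree. Applying $\partial_{t_1}+\zeta$ repeatedly would give elements of all degrees $\ge-1$, contradicting index zero. For $m=p+1$ the operator (\ref{KS}) raises degrees by one, and the same argument works at every $t$.
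\end{proof}

By \cite{SCH}, a point of the big cell with these two symmetries defines a quantum curve of bi-degree $(p,m-p)$, the operators acting in the variable $t_1$. Our times have the opposite sign to those of \cite{LS}. The point has a basis $f_j=\zeta^j+\sum_{i\ge1}a_{ji}\zeta^{-i}$, $j\ge0$, and its $\tau$-function \cite{SW} is determined up to a constant by
\begin{equation}\label{sato}
\partial_{t_k}\log\tau=-\sum_{i+j=k}a_{ji}.
\end{equation}
Let $\bF$ be the matrix whose rows are the vectors $\phi$ of a basis of the $p$-dimensional space in (ii). Put
\begin{equation}\label{B}
\bB=\bF^{-1}\partial_x\bF,\qquad\theta=\bB_{\zeta\zeta}\,dX .
\end{equation}
Then
\begin{equation}\label{tau}
\partial_{t_k}\log\tau=\frac1{2\pi i}\lim_{r\to\infty}\oint_{|\zeta|=r}\zeta^k\theta=\frac1{2\pi i}\iint\zeta^k\,d\theta .
\end{equation}
To see this, set $K(\zeta,\eta)=(\zeta-\eta)^{-1}-\sum a_{ji}\zeta^{-i}\eta^{-j-1}$. Expanding in $1/\eta$ shows that $(\zeta^p-\eta^p)K$ is a combination of $f_0(\zeta),\dots,f_{p-1}(\zeta)$. It equals $X'(\eta)$ at $\zeta=\eta$ and vanishes at the other points with $\zeta^p=\eta^p$. Divided by $\sqrt{X'(\zeta)X'(\eta)}$, it is therefore the expansion of the $(\eta,\zeta)$ entry of $\bF(\eta^p)^{-1}\bF(\zeta^p)$. Differentiating at $\zeta=\eta$ gives $\theta\sim-\sum a_{ji}\zeta^{-i-j-1}d\zeta$, and (\ref{tau}) follows.

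\subsection{The standard frame}\label{rule}

Let $X=\zeta^p$. Cut the $\zeta$-plane along a curve that meets each circle $|\zeta|=r$ once. On the cut plane fix a branch of $\sqrt{X'}$ and a real function $\sigma$. The following rule treats the $p$ points over $x$ one after another, starting with the list $(0,1,\dots,p)$.

\begin{quote}
Suppose that the list is $(k_0,\dots,k_r)$ when $\zeta$ is treated, and that $l$ of the points already treated have smaller argument. Let $s$ be the point of $[0,r]$ nearest to $\sigma(\zeta)-l$. Let $d,d'\in[0,r]$ be consecutive integers enclosing $s$, with $d$ the nearer one. Put
$$e(\zeta)=(-1)^{d+l}\big([k_d]-[k_{d'}]\big)$$
and remove $k_d$ from the list.
\end{quote}

The later points $\zeta'$ receive a basis of the part of $H$ supported on the remaining list. For a fixed order of treatment there are two kinds of jumps.
\begin{itemize}
\item If $\sigma(\zeta)$ crosses a value in $\frac12+\mathbb Z$, then $d$ and $d'$ may be exchanged. The vector $e(\zeta)$ is unchanged, and the later vectors change by multiples of it. The walls are $(\zeta',\zeta)$.
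\item If $\sigma(\zeta)$ crosses an integer, then $d'$ may change. Only $e(\zeta)$ changes, by a combination of later vectors. The walls are $(\zeta,\zeta')$.
\end{itemize}
Both kinds satisfy the wall inequality for $\Omega$ provided that
\begin{equation}\label{dom}
\arg\Omega\equiv2\pi\sigma\pmod{2\pi},\qquad\re\frac{\Omega(\zeta')}{\Omega(\zeta)}<1\quad\textrm{for all later }\zeta' .
\end{equation}
Simultaneous jumps can be made one at a time.

In the \emph{one-sided rule} the points are treated in order of increasing argument. We assume that $\sigma=0$ on the first bank of the cut and that $2\pi\,\partial\sigma/\partial\arg\zeta\ge p+1$. Let $\zeta_0$ lie on the cut. On the first bank it is treated first, receives $[0]-[1]$ and removes $0$. The $j$-th of the other points has $l=j$ and $\sigma>j$. On the second bank $\zeta_0$ is treated last. For each other point, $l$ drops by one, $s$ grows by one, and the list gains the initial entry $0$. So these points receive the same vectors as before, and $\zeta_0$ receives $(-1)^{p-1}([0]-[k])$ for some $k$. The branch of $\sqrt{X'}$ also changes by $(-1)^{p-1}$. Hence \emph{the points of the cut are free, and the only additional walls have their first member on the cut.}

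The \emph{standard frame of type $m$} is given by the one-sided rule with the cut $\zeta>0$, with $\sigma=m\arg\zeta/2\pi$, and with $\sqrt{X'}>0$ on the first bank. It is adapted to $\zeta^m$, because the ratios in (\ref{dom}) are roots of unity different from $1$.

From now on $\tau$ denotes the $\tau$-function of the standard frame of type $n$, with $t_n=p/n$. For $(2,3)$ this frame jumps on three consecutive rays out of five. These are the Stokes data of a tritronqu\'ee solution of Painlev\'e I \cite{KAP}.

In the standard frame the values of $\sigma$ over $x$ are more than $1$ apart. Thus a point with $0\le\sigma\le p$ removes the integer nearest to $\sigma$, and we have:
\begin{itemize}
\item[(S1)] A point with $\sigma=k+\frac12<p$ receives $(-1)^k([k]-[k+1])$.
\item[(S2)] Let $s_0<\dots<s_r$ be the integers left by the points with $0\le\sigma\le p$. The remaining points, taken counterclockwise from $\sigma=p$, receive $(-1)^p([s_j]-[s_{j-1}])$ for $j=r,\dots,1$.
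\end{itemize}

\begin{lem}\label{unique}
Two radial frames adapted to $\zeta^m$ that have the same vectors $e(\zeta)$ on the rays $\zeta^m<0$ are equivalent.
\end{lem}

\begin{proof}
On such a ray $\zeta$ is the lowest sheet, so $e(\zeta)$ has a well-defined value $v$. Move $\zeta$ to an adjacent ray $\zeta^m>0$. For each other sheet $\zeta'$, the function $\re(\zeta^m-\zeta'^m)$ changes sign once, so the set of lower sheets only grows. The affine space $e(\zeta)+\operatorname{span}\{e(\zeta'):\zeta'\textrm{ lower}\}$ is preserved by jumps, and therefore contains $v$ throughout. Over every $x$ these vectors $v$ form a basis equivalent to both frames.
\end{proof}

\subsection{A critical point of type $(p,1)$}

Now let $X=(z-1)^pz^{1-p}$. With $V_2$ as in (\ref{V2}), put
$$S_x(y)=xy-V_2(y)+\log(1-y),\qquad S_x'(y)=x-\frac{y^p}{1-y}.$$
The saddle points are $u=1-1/z$ with $X(z)=x$. Let $\Omega_0(z)=S_{X(z)}(u)$. Then
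$$d\Omega_0=u\,dX,\qquad \Omega_0=\tfrac p{p+1}\zeta^{p+1}+\cdots\ \textrm{ at }z=1,\qquad\Omega_0=X-\log z+O(1)\ \textrm{ at }z=\infty .$$

The function $\re S_x$ has $p+1$ valleys. One is the point $y=1$, which we label $[0]$. The other $p$ lie at infinity. A \emph{thimble} of $u$ is a path between valleys that crosses $u$ in the direction $(dX/du)^{-1/2}=z^{-1}X'(z)^{-1/2}$ and otherwise stays strictly below the level of $u$. We identify it with its boundary in $H$. By Morse theory, thimbles of the $p$ saddles form a basis of $H$, and two choices are equivalent with respect to $\Omega_0$. A choice made at $x\notin\Sigma$ remains valid nearby.

\begin{lem}\label{thimble}
For large $R$ there is a frame with integral vectors and the following properties.
\begin{enumerate}
\item[(i)] It is adapted to $\Omega_0$ on all walls $(z,w)$ with $|z|\le R$.
\item[(ii)] Near $x=0$ it is the standard frame of type $p+1$.
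\item[(iii)] Near $x_c$ its walls involve only the two sheets meeting at $z_c$. Near $z=0$ it consists of thimbles.
\item[(iv)] All $z>1$ and all $z$ with $|z|\ge R$ are free.
\end{enumerate}
\end{lem}

\begin{proof}
We choose bases near $0,x_c,\infty$ and along $x>0$. Elsewhere we use thimbles on a fine subdivision.

As $x\to0$, rescaling turns $S_x$ into $xy-y^{p+1}/(p+1)$. Continue the thimbles of this function along the $p+1$ descending lines of $S_0$ from $y=0$. This gives thimbles of $S_x$ valid in small sectors. Since they span $H$, the descending lines end in distinct valleys. We label by $[k]$ the valley reached from the direction $2\pi k/(p+1)$, which agrees with the definition of $[0]$.

Suppose that $\arg\zeta=2\pi(k+\frac12)/(p+1)$. The thimble of the limit function is then $y=\zeta re^{i\alpha}$ with
$$r^p=\frac{(p+1)\sin\alpha}{\sin(p+1)\alpha},\qquad|\alpha|<\frac\pi{p+1}.$$
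With our orientation its class is $(-1)^k([k]-[k+1])$, where $[p+1]=[0]$. For $k<p$ this is (S1). For $k=p$ it is (S2), since the other points remove $1,\dots,p-1$. By Lemma \ref{unique} we may use the standard frame near $0$.

At $x_c$ the same rescaling, with a cubic limit function, handles the two merging saddles. The other thimbles persist in a full neighbourhood of $x_c$. As $x\to\infty$, the $p-1$ large saddles are governed by $xy+y^p/p$. The thimbles of this function give a radial family of bases of $H'$, adapted to the leading terms. For the remaining vector we use thimbles up to $|z|=R+1$, and any integral vector in $[0]+H'$ beyond.

Finally let $x>0$. For $0<\arg y\le\pi/p$ one has $0<\arg(y^p/(1-y))<2\pi$. So the only saddle in the sector $|\arg y|\le\pi/p$ is the one in $(0,1)$, which corresponds to $z>1$. On the ray $\arg y=\pi/p$,
$$\operatorname{Im}\big(yS_x'(y)\big)=\operatorname{Im}\Big(xy+|y|^p\frac y{1-y}\Big)>0 .$$
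By symmetry, and since $S_x'(0)>0$, no descending gradient line enters the sector. Hence the other saddles have thimbles that avoid $y=1$, and we use these on the faces meeting $x>0$. The remaining thimble must end at $y=1$. This proves (iv).
\end{proof}

\subsection{A critical point of type $(p,q)$}

\begin{prop}\label{critical}
There are a function $\Omega$ and a frame with integral vectors, adapted to $\Omega$, such that:
\begin{enumerate}
\item[(i)] $\Omega-\Omega_0$ is a polynomial in $z$ of degree $M>n+3$, with positive leading coefficient, divisible by $(z-z_c)^3$.
\item[(ii)] $\Omega=c_*\zeta^n+O(\zeta^{n+1})$ with $c_*>0$, and near $x=0$ the frame is standard of type $n$.
\item[(iii)] Lemma \ref{thimble}(iii) holds. All large $z$ are free, and there $e(z)$ jumps only over rays on which $x^M>0$.
\end{enumerate}
\end{prop}

Thus $X$ and $Y=d\Omega/dX$ are Laurent polynomials in $z$ that vanish to orders $p$ and $q$ at $z=1$.

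\begin{proof}
\emph{Step 1: the spiral.} Let $\epsilon=1/(5n)$. On the part $|\arg\zeta|<5\pi n/2$ of the Riemann surface of the logarithm put
$$G(\zeta)=(1+\zeta^{-\epsilon})^{-(q-1)/\epsilon},\qquad\Theta=\zeta^{p+1}G .$$
Then $\Theta\sim\zeta^n$ at $0$ and $\Theta\sim\zeta^{p+1}$ at $\infty$. Moreover
$$\frac{\zeta\Theta'}\Theta=p+1+\frac{q-1}{1+\zeta^\epsilon}$$
has real part between $p+1$ and $n$, and positive imaginary part for $\arg\zeta<0$. So $|\Theta|$ is a decreasing function of $\arg\zeta\in[-2\pi n,0]$.

Let $\zeta'=e^{2\pi ij/p}\zeta$ with $0<j<p$, both arguments lying in this range. The ratio $\Theta(\zeta')/\Theta(\zeta)$ has modulus less than $1$. As $|\zeta|\to0$ or $\infty$ it tends to a root of unity different from $1$, because $n$ and $p+1$ are prime to $p$. Hence, for some $c>0$,
\begin{equation}\label{margin}
\re\big(\Theta(\zeta')/\Theta(\zeta)\big)\le1-c .
\end{equation}

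For large $L$ define $\varphi$ to be $n\arg\zeta$ for $|\zeta|\le1/L$, to be $\arg\Theta$ for $2/L\le|\zeta|\le L/2$, and to be $(p+1)\arg\zeta$ for $|\zeta|\ge L$. In between take convex combinations with weights linear in $|\zeta|$. Then $p+1\le\partial\varphi/\partial\arg\zeta\le n$, and $\varphi-\arg\Theta\to0$ uniformly as $L\to\infty$. Put
$$\sigma=\frac\varphi{2\pi}+n(p+1).$$
The curve $\sigma=0$ has the form $\arg\zeta=\alpha(|\zeta|)\in[-2\pi n,-2\pi(p+1)]$. It projects to a spiral that lies on the positive axis near $0$ and near $\infty$. Identify the plane cut along this spiral with the region $\alpha<\arg\zeta<\alpha+2\pi$, and apply the one-sided rule.

The resulting frame is standard of type $n$ for $|\zeta|\le1/L$ and standard of type $p+1$ for $|\zeta|\ge L$. The branches of $\sqrt{X'}$ match because $(p-1)(q-1)$ is even. By (\ref{margin}), for large $L$ all walls $(\zeta_1,\zeta_2)$ with $\zeta_1$ off the cut satisfy
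\begin{equation}\label{margin2}
\re\big(\Theta(\zeta_1)-\Theta(\zeta_2)\big)\ge\tfrac c4\big(|\Theta(\zeta_1)|+|\Theta(\zeta_2)|\big).
\end{equation}

\emph{Step 2: insertion.} Shrink this frame by a small factor $\delta$ and substitute it for the frame of Lemma \ref{thimble} in $|\zeta|\le L\delta$. The spiral, continued along $z>1$, is a cut consisting of free points. Choose a polynomial $\varpi$, divisible by $(z-z_c)^3$, with $\varpi-\Omega_0=O(\zeta^{n+1})$. On the cut disc $|z|\le R$ put
$$\Omega_1=\Omega_0-\varpi+\varpi\,G\Big(\frac{z-1}\delta\Big).$$
On the walls of Lemma \ref{thimble}(i), the difference $\re(\Omega_0(z)-\Omega_0(w))$ is at least a fixed positive multiple of $|\varpi(z)|+|\varpi(w)|$. Outside $|\zeta|<L\delta$ the factor $G$ is uniformly close to $1$ if $L$ is large. So these inequalities persist for $\Omega_1$. Fix such an $L$. For $|\zeta|\le L\delta$,
$$\Omega_1=\tfrac p{p+1}\,\delta^{p+1}\,\Theta(\zeta/\delta)\,\big(1+O(\delta)\big),$$
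so (\ref{margin2}) applies there for small $\delta$. Fix such a $\delta$, and put $\Pi=(z-1)^n(z-z_c)^3$. For some $c'>0$ we now have
\begin{equation}\label{margin3}
\re\big(\Omega_1(z)-\Omega_1(w)\big)\ge c'\big(|\Pi(z)|+|\Pi(w)|\big)
\end{equation}
on all walls with $|z|\le R$ and $z$ off the cut.

\emph{Step 3: the walls on the free sheet.} Remove from the disc $|z|\le R$ a thin open channel of free points around the cut, shaped like a sector near $z=1$. What remains is a closed Jordan domain $D$ with $1\in\partial D$. All other points of $\partial D$, and all exterior points, are free. We may assume that $\partial D$ meets the preimage of the graph in finitely many points $b_1=1,b_2,\dots$.

Join each $b_j$ to $\infty$ by an arc outside $D$. Take the arcs disjoint, and radial for $|z|\ge2R$ with arguments in $2\pi\mathbb Q$. Let the arc from $1$ start along $z>1$. Between two consecutive arcs, redefine $e(z)$ to be its value on the adjacent piece of $\partial D$. This is again a frame, since the vectors on the other sheets span $H'$. It is unchanged near $x=0$.

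The walls with $z\notin D$ now have $z$ on an arc and $w\in D$. At the foot $b_j\neq1$ of an arc, the jump of $e$ involves only sheets lower than $b_j$. Write $\Omega_1=\Omega_0-\varpi+\Pi h$. The function $h$ is continuous on $D$, including at $z=1$, and holomorphic inside. Extend it continuously to the parts of the arcs in $|z|\le4R$. We take it constant near each foot, and further on we make $\re\Omega_1$ larger than its values on all other sheets. Then (\ref{margin3}) holds on these walls too, with a smaller $c'$.

\emph{Step 4: approximation.} The union of $D$ and the truncated arcs is compact with connected complement. By Mergelyan's theorem we may replace $h$ by a polynomial with the same value at $1$, while keeping (\ref{margin3}) with a smaller constant. Now add
$$(z/3R)^M-r_M(z)$$
to $\Omega_1$. Here $M$ is such that $z^M>0$ on the radial parts of the arcs, and $r_M$ is the remainder of $(z/3R)^M$ modulo $(z-1)\Pi$.

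As $M\to\infty$, the coefficients of $r_M$ tend to $0$, and the added term is $o(1)|\Pi|$ on $|z|\le2R$. On the radial parts $(z/3R)^M$ only improves the inequalities, and for $|z|\ge4R$ it dominates all other terms. So a large $M$ gives the required $\Omega$. Finally, bend the far ends of the arcs slightly so that their images under $X$ are radial.
\end{proof}

\section{The double scaling limit}

Fix the data of Proposition \ref{critical}. Define polynomials $V_1$ and $v_k$, $1\le k<n$, by the following conditions at $z=\infty$:
$$V_1(X)=\Omega+\log z+O(1/z),\qquad v_k(X)=\omega_k+O(1/z),\qquad\omega_k=z(z-1)^k\Big(\frac{z-z_c}p\Big)^3 .$$
Let $\Gamma_j$ be the rays from $x=0$ in the directions of the arcs, numbered counterclockwise. Let $\epsilon_j\in[0]+H'$ be the value of $e(z)$ for large $z$ between $\Gamma_j$ and $\Gamma_{j+1}$. Then $\gamma_j=\epsilon_{j-1}-\epsilon_j\in H'$ is an integral combination of contours joining valleys at $y=\infty$. Put
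$$\kappa=\sum_j\Gamma_j\times\gamma_j .$$
This is a cycle, since $\sum\gamma_j=0$. With $a_N=(Nnc_*/p)^{1/n}$, set
$$v=\sum_kt_ka_N^kv_k,\qquad\omega=\sum_kt_ka_N^k\omega_k,\qquad U=NV_1+v .$$
Let $Z_N(t)$ be the integral (\ref{Z}) with $NV_1$ replaced by $U$. It converges absolutely and is entire in $t$. Finally, integrating over a large circle in the $z$-plane, put
$$C_N(t)=-\frac1{2\pi i}\oint v(X)\;d\Big(NV_1(X)-N\Omega+\tfrac12\big(v(X)-\omega\big)\Big).$$

\begin{thm}\label{main}
Let $p,q\ge2$ be co-prime. The $\tau$-function of the quantum curve of bi-degree $(p,q)$ defined in Section \ref{rule} is entire. There are constants $c_N\ne0$ such that
$$\lim_{N\to\infty}c_N\,e^{-C_N(t)}Z_N(t)=\tau(t)$$
locally uniformly in $t\in\CC^{p+q-1}$.
\end{thm}

We first isolate the analytic part of the proof. Fix a smoothed frame for either of the two maps $X$. Consider a sequence of exponents $\Omega_N$ in (\ref{dbar}), and scales $r_{b,N}\to0$ for $b\in\Sigma$. Assume the following.
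\begin{itemize}
\item[(A)] $\rho|\bA|+\rho^2|\nabla\bA|\le C\exp\big(-c\min_b|x-b|/r_{b,N}\big)$, with $C$ and $c>0$ independent of $N$.
\item[(B)] Near each $b\in\Sigma$ the walls involve only the sheets that meet over $b$. On these sheets, in the coordinate $\tilde x=(x-b)/r_{b,N}$, the function $\Omega_N$ converges locally uniformly to an exponent as in Proposition \ref{KP} whose point $W$ lies in the big cell. For $b\ne0$ one may first subtract a holomorphic function of $x$.
\end{itemize}

\begin{prop}\label{compact}
For large $N$, no entire $\Phi\ne0$ has $\phi=O(|x|^{-1/2})$. Suppose also that there are $p$ independent entire $\Phi$ with $\phi=O(|x|^{1/2})$, and form $\bF$, $\bB$, $\theta$ from them as in (\ref{B}). Then $\bF$ is invertible and $|\bB|\le C/\rho$. Normalized by $\bF=1$ at $\tilde x=x/r_{0,N}=1$, it satisfies
\begin{equation}\label{growth}
|\bF|\le C\big(|\tilde x|^{1/2}+|\tilde x|^{-1/2}\big).
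\end{equation}
Moreover it converges with its derivatives, locally uniformly in $\tilde x\ne0$, to the corresponding matrix of the limit problem at $0$.
\end{prop}

\begin{proof}
Write $\|\phi\|_s=\sup\rho^s|\phi|$. Let $\hat\rho(z)$ be the distance to $X^{-1}(\Sigma)\cup\{0\}$. Then $\rho(X(z))$ is comparable to $|X'(z)|\hat\rho(z)$, and
$$\iint\frac{\hat\rho(w)^{-3/2}}{|z-w|}\,d^2w\le C\hat\rho(z)^{-1/2}.$$
A holomorphic function that is $O(\hat\rho^{-1/2})$ vanishes. Applying this to $f$, we get $\|\phi\|_{1/2}\le C\|\db\phi\|_{3/2}$ for every smooth $\phi$ with $\|\phi\|_{1/2}<\infty$. We claim that for such $\phi$ and all large $N$,
\begin{equation}\label{apriori}
\|\phi\|_{1/2}\le C\|\db\phi-\phi\bA\|_{3/2}.
\end{equation}

Otherwise, along a subsequence, there are $\phi_N$ of norm $1$ for which the right side tends to $0$. Then $\|\phi_N\bA\|_{3/2}$ is bounded below. By (A) and (B) we may assume that, for some $b$, the components of $\phi_N$ on the sheets meeting over $b$ have norm bounded below on a fixed disc in $\tilde x$. Keep only these components, and multiply them by $r_{b,N}^{1/2}$. On every fixed disc the corresponding functions $\Phi_N$ satisfy
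$$|\Phi_N|\le C|\tilde x|^{-1/2},\qquad|\db\Phi_N|\le o(1)|\tilde x|^{-3/2}.$$
The Cauchy transform of $\db\Phi_N$ over the disc is $o(1)|\tilde x|^{-1/2}$. Subtracting it leaves a holomorphic function with a removable singularity, which is uniformly bounded. So a subsequence converges, in the weighted norm on each disc, to an entire $\Phi\ne0$ with $|\phi|\le|\tilde x|^{-1/2}$. This contradicts (B) and Proposition \ref{KP}(ii). Thus (\ref{apriori}) holds, and it gives the first assertion.

If a combination of the $p$ given functions vanished at a point $x'$, division by $x-x'$ would contradict the first assertion. Hence $\bF$ is invertible. The same argument shows that an entire $\Phi$ with $\phi=O(|x|^{1/2})$ is determined by its value at one point.

Fix $x'\notin\Sigma$, and a disc around it whose radius is a small fixed multiple of $\rho(x')$. By (A), a Neumann series gives a solution of $\db\bT=\bT\bA$ on this disc with $\bT(x')=1$, $|\bT^{\pm1}|\le2$ and $|\nabla\bT|\le C/\rho(x')$. Let $\chi$ be a cutoff function for the disc, equal to $1$ on the concentric disc of half the radius. Put
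$$\mathbf G(x)=\frac{\bF(x')^{-1}\bF(x)-\chi(x)\bT(x)}{x-x'} .$$
This is smooth at $x'$ because $\bF\bT^{-1}$ is holomorphic, and $\db\mathbf G-\mathbf G\bA=-\db\chi\,\bT/(x-x')$. By (\ref{apriori}),
$$|\mathbf G(x)|\le C\rho(x)^{-1/2}\rho(x')^{-1/2}.$$
Since $\mathbf G(x')=\bB(x')-\partial\bT(x')$, this bounds $\bB$. Taking $x'=r_{0,N}$ gives (\ref{growth}).

The underlying entire functions are therefore locally bounded in $\tilde x$. Any limit solves the limit problem, with growth $O(|\tilde x|^{1/2})$ and the prescribed value at $\tilde x=1$. These conditions determine it, so the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T\subset\CC^{n-1}$ be the set where $W_t$ lies in the big cell. At first let $t$ range over a compact subset of $T$. Uniformity in $t$ follows by applying Proposition \ref{compact} along convergent sequences $t^{(N)}$.

\emph{The hypotheses.} Put $\Omega_N=N\Omega+\omega$, $r_{0,N}=a_N^{-p}$ and $r_{x_c,N}=N^{-2/3}$. Note that $\exp\Omega_N$ is single-valued. On the walls, $\re(\Omega(z)-\Omega(w))$ is comparable to $|x|^{n/p}$ near $0$, to $|x-x_c|^{3/2}$ near $x_c$, and to $|x|^{p/(p-1)}$ or $|x|^M$ near $\infty$. The term $\omega$ is $O(1+|a_N\zeta|^{n-1})$ near $z=1$. On the remaining walls it is negligible against $N$ times these quantities. This gives (A).

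In the variable $\tilde\zeta=a_N\zeta$, the function $\Omega_N$ tends to $\frac pn\tilde\zeta^n+\sum t_k\tilde\zeta^k$. At $x_c$, after subtracting the mean over the two sheets, it tends to a cubic monomial. Proposition \ref{KP}(iii), with two sheets and $m=3$, applies to the latter. This gives (B).

\emph{Entire functions from the matrix model.} For polynomials $h(x)$, $g(y)$ and for $\gamma\in H'$, put
$$\hat g_\gamma(x)=\int_\gamma g(y)e^{N(xy-V_2(y))}dy,\qquad\langle h,g\rangle=\frac1{2\pi i}\sum_j\int_{\Gamma_j}h\,e^{-U}\hat g_{\gamma_j}\,dx .$$
Then $Z_N=\det\langle x^k,y^l\rangle_{0\le k,l<N}$. Define
$$\mathcal C_g(x)=\frac1{2\pi i}\sum_j\int_{\Gamma_j}\frac{e^{-U(s)}\hat g_{\gamma_j}(s)}{x-s}\,ds\ \sim\ \sum_{k\ge0}\langle x^k,g\rangle\,x^{-k-1}.$$
By rotating the rays one sees that each branch has this expansion in a slightly enlarged sector. Set $\Phi_g(\gamma)=\hat g_\gamma$ for $\gamma\in H'$, and $\Phi_g(\epsilon_j)=e^U\mathcal C_g$ between $\Gamma_j$ and $\Gamma_{j+1}$. The Plemelj formula shows that $\Phi_g$ is holomorphic across the rays. Its singularity at $0$ is at most logarithmic, so $\Phi_g$ is entire.

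Keep $N$ fixed, and let $f_g$ be the function attached to $\Phi_g$. As $z\to0$ the frame consists of thimbles, and the saddle point method shows that $|f_g|$ is comparable to
$$\big|g(u)(1-u)^{-N}\big|\,|du/dz|^{1/2},\quad\textrm{hence to}\quad|z|^{N-1-\deg g}.$$
In particular $g\mapsto\Phi_g$ is injective. As $z\to\infty$ we have $U(X)-\Omega_N=N\log z+O(1/z)$. So $f_g=O(z^{N-k-1})$ if $g$ is orthogonal to $1,\dots,x^{k-1}$.

If $Z_N$ were zero, some $g\neq0$ of degree less than $N$ would be orthogonal to $1,\dots,x^{N-1}$. It would have $\phi=O(|x|^{-1/2})$. Hence $Z_N(t)\ne0$ for large $N$. The $g$ of degree at most $N+p-2$ that are orthogonal to $1,\dots,x^{N-2}$ form a space of dimension at least $p$, and they have $\phi=O(|x|^{1/2})$. So all conclusions of Proposition \ref{compact} hold.

\emph{The logarithmic derivative.} Let $g_0,\dots,g_{N-1}$ be the polynomials of degree less than $N$ that are dual to $1,\dots,x^{N-1}$. Then
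\begin{equation}\label{var}
\partial_{t_k}\log Z_N=-a_N^k\sum_l\langle v_kx^l,g_l\rangle=-\frac{a_N^k}{2\pi i}\lim_{r\to\infty}\oint_{|x|=r}v_k\sum_lx^l\mathcal C_{g_l}\,dx .
\end{equation}
Let $c_0\in H^*$ be the co-efficient of $[0]$. For fixed $x'$ consider
$$e^{-U(x')}\Big(e^{U(x)}c_0-(x-x')\sum_lx'^{\,l}\,\Phi_{g_l}(x)\Big).$$
This function is entire and equals $c_0$ at $x=x'$. It has $\phi=O(|x|^{1/2})$, because $\mathcal C_{g_l}=x^{-l-1}+O(x^{-N-1})$. Let $x'=X(z)$ with $z$ large. Since $z$ is free, $c_0$ is the covector dual to $e(z)$. So our function gives the row $z$ of $\bF(x')^{-1}\bF(x)$, up to a constant factor. Differentiating at $x=x'$ yields
$$\theta=d\big(U(X)-\Omega_N\big)-\sum_lX^l\,\mathcal C_{g_l}(X)\,dX ,$$
where the two branches of $\mathcal C_{g_l}$ are averaged near the rays.

The identity $\oint v_k\,dv_l=0$ shows that $\oint v_k(X)\,d(v_l(X)-\omega_l)$ is symmetric in $k$ and $l$. Therefore
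$$\partial_{t_k}C_N=-\frac{a_N^k}{2\pi i}\oint v_k(X)\,d\big(U(X)-\Omega_N\big).$$
Combine this with (\ref{var}). At $z=\infty$ both $v_k(X)-\omega_k$ and $\theta/dz$ are $O(1/z)$, so
\begin{equation}\label{stokes}
\partial_{t_k}\big(\log Z_N-C_N\big)=\frac1{2\pi i}\lim_{r\to\infty}\oint_{|z|=r}a_N^k\omega_k\,\theta=\frac1{2\pi i}\iint a_N^k\omega_k\,d\theta .
\end{equation}
There are no further boundary terms. Indeed $|\bB|\le C/\rho$ and $\omega_k$ vanishes at $0$, $1$ and $z_c$, while $\theta$ is regular at the other points over $x_c$.

\emph{The limit.} We have $\db\bB-\partial\bA=[\bB,\bA]$, and $\bA$ has zero diagonal. Hence $d\theta=[\bB,\bA]_{zz}\,d\bar x\wedge dx$. By (A), the part of the last integral in (\ref{stokes}) outside fixed neighbourhoods of $1$ and $z_c$ tends to $0$. Near $z_c$ one has $a_N^k\omega_k=O(N^{k/n-1}|\tilde x|^{3/2})$, so this part is $O(N^{k/n-1})$. Near $1$ we have $a_N^k\omega_k\to\tilde\zeta^k$, and the rescaled integrand is bounded by $C|\tilde x|^{k/p-2}e^{-c|\tilde x|}$. Dominated convergence, Proposition \ref{compact} and (\ref{tau}) now give
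$$\partial_{t_k}\big(\log Z_N-C_N\big)\longrightarrow\partial_{t_k}\log\tau ,$$
locally uniformly on $T$.

By Proposition \ref{KP}, the complement of $T$ is a proper analytic subset, so $T$ is connected. Choose $c_N$ so that $c_Ne^{-C_N}Z_N=\tau$ at one point of $T$. Integration gives the asserted convergence on $T$. Every point of $\CC^{n-1}$ is the centre of a polydisc, in suitable linear coordinates, whose distinguished boundary lies in $T$. By the maximum principle the entire functions $c_Ne^{-C_N}Z_N$ converge locally uniformly everywhere, and their limit extends $\tau$.
\end{proof}

The limit does not depend on the choices made in Proposition \ref{critical}. In particular it is unchanged if one adds to $\Omega$ any sufficiently small polynomial of degree less than $M$ that is divisible by $(z-1)\Pi$.

\section{Application to the genus expansion of 2D quantum gravity}\label{genus}

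For $\xi=\frac p{p+1}\zeta^{p+1}$ there is a unique point of the big cell that is stable under $\zeta^p$ and (\ref{KS}), see \cite{KS}. Let $\tau_{p,1}$ be its $\tau$-function, viewed as a formal series in the deviations of all KP times $s_1,s_2,\dots$ from the coefficients of $\xi$. After a rescaling of the times, $\log\tau_{p,1}$ is the generating series of Witten's $p$-spin intersection numbers in all genera \cite{FSZ}. Turning on the times up to $s_{p+q}$ gives the genus expansion of the $(p,q)$ model around the topological point. We show that this expansion is asymptotic to the limit in Theorem \ref{main}.

Let $\beta=e^{-i\pi p/(p+1)}$, and for $\varepsilon>0$ put
$$\xi_\varepsilon(\zeta)=\frac p{p+1}\,\zeta^{p+1}(1+\varepsilon\beta\zeta)^{q-1}=\sum_ks_k(\varepsilon)\zeta^k .$$
Let $\lambda$ be the number of argument $\frac{\pi p}{p+1}-\frac{\pi p}n$ with $\lambda^ns_n(\varepsilon)=p/n$, and put $t_k(\varepsilon)=\lambda^ks_k(\varepsilon)$. Then $t(\varepsilon)\to\infty$ as $\varepsilon\to0$.

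\begin{thm}
For small $\varepsilon$ one has $\tau(t(\varepsilon))\ne0$. For $l\ge1$ and $k_1,\dots,k_l<n$,
$$\lambda^{k_1+\dots+k_l}\,\frac{\partial^{\,l}\log\tau}{\partial t_{k_1}\cdots\partial t_{k_l}}\big(t(\varepsilon)\big)\ \sim\ \frac{\partial^{\,l}\log\tau_{p,1}}{\partial s_{k_1}\cdots\partial s_{k_l}}\big(s(\varepsilon)\big)$$
to all orders as $\varepsilon\to0$, the right side being a formal power series in $\varepsilon$.
\end{thm}

\begin{proof}
We first construct a frame for $X=\zeta^p$ adapted to $\xi_1$. Put $w=\beta\zeta$, cut along $w<0$, and let
$$\sigma=\frac p2+\frac{(p+1)\arg w+(q-1)\arg(1+w)}{2\pi}.$$
Then $2\pi\sigma\equiv\arg\xi_1$. As in Step 1 of Proposition \ref{critical}, modify $\sigma$ slightly so that it equals its angular limits near $0$ and $\infty$. Apply the rule of Section \ref{rule}, treating the points in order of increasing $|\arg w|$. A point near the cut is treated last, and its vector depends only on $(-1)^l$. So there is no jump on the cut.

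Two points with opposite values of $\arg w$ may be treated in either order. Indeed, suppose that $j$ points lie between them, so that $r=p-j\ge2$. Their values of $\sigma$ have sum $p$ and differ by more than $j+1$. The two values of $s$ are therefore symmetric in $[0,r]$, and the smaller one is less than $(r-1)/2$. Hence neither point removes an entry used by the other. Every wall is thus generated by pairs in which the later point has strictly larger $|\arg w|$, and so strictly smaller $|\xi_1|$. By (\ref{dom}) the frame is adapted.

In the coordinate $\eta=e^{i\pi p/n}w$ one has $\xi_1\sim\frac p{p+1}\eta^n$ and $\sigma=n\arg\eta/2\pi$ near $\infty$. There the points with $0\le\sigma\le p$ are treated first, and each removes the integer nearest to $\sigma$. The others remove the last entry of the list if $\sigma>p$, and the first if $\sigma<0$. So (S1) and (S2) hold. By Lemma \ref{unique} the frame is equivalent near $\infty$ to the standard frame of type $n$.

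Now apply Proposition \ref{compact} with $N=\varepsilon^{-p-1}$, $r_{0,N}=\varepsilon^p$ and $\Omega_N(\zeta)=N\xi_1(\zeta)=\xi_\varepsilon(\zeta/\varepsilon)$. Hypothesis (B) holds by Proposition \ref{KP}(iii). We conclude that $t(\varepsilon)\in T$ for small $\varepsilon$, so $\tau(t(\varepsilon))\ne0$.

Let $W^\varepsilon$ be the point $W_{t(\varepsilon)}$ written in the coordinate $\tilde\zeta=\zeta/\varepsilon$, and let $W^0$ be the point of $\tau_{p,1}$. Consider the functions $f$ attached to the rows of $\bF$. By (\ref{growth}), each is the sum of a polynomial of degree less than $p$ and the Cauchy transform of $\db f$. By (A), $|\db f|\le C|\tilde\zeta|^{-3/2}e^{-c|\tilde\zeta|}$. So the polynomial and all moments of $\db f$ converge as $\varepsilon\to0$. These are the coefficients of the expansion of $f$. The $p$ expansions generate $W^\varepsilon$ over $\CC[\tilde\zeta^p]$, and hence each affine coordinate $a_{ji}$ of $W^\varepsilon$ tends to that of $W^0$.

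Under the KP-flows each $\partial a_{ji}/\partial s_k$ is a universal polynomial in the affine coordinates. By induction, all $\varepsilon$-derivatives of the $a_{ji}$ have limits at $\varepsilon=0$, and these limits agree with those given by the formal KP-orbit of $W^0$. The theorem follows from (\ref{sato}) and Taylor's formula.
\end{proof}

\end{document}
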